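\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{The Duffin--Schaeffer problem on Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Duffin--Schaeffer conjecture, proved by Koukoulopoulos and Maynard, removes all regularity assumptions from Khintchine's theorem. For self-similar measures Khintchine's theorem is also known, but its proofs need a monotonic approximation function $\psi$. We prove the Duffin--Schaeffer dichotomy, with an asymptotic count of the solutions, on every missing-digit Cantor set with a sufficiently small proportion of missing digits. The function $\psi$ is arbitrary, subject to a size restriction $\psi(q) \ll q^{-1+c}$. Some size restriction is necessary. In particular, the Erd\H os--Vaaler theorem holds on these sets. For prime denominators we reach all bases $b \geq 5$ with one missing digit. For example, almost every number without the decimal digit $7$ has infinitely many convergents with prime denominator.
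\end{abstract}
\maketitle

\section{Introduction and statement of results}

Given $\psi: \mathbb{N} \to [0,1/2]$, let $\mathcal{E}_q$ be the set of real $x$ for which
$$
\left| x - \frac{a}{q} \right| < \frac{\psi(q)}{q} \qquad \text{for some integer $a$ with $(a,q)=1$}.
$$
Let $W(\psi)$ consist of the $x \in [0,1]$ lying in infinitely many $\mathcal{E}_q$, and put
$$
N(x,Q) = \sum_{q \leq Q} \mathbf{1}_{\mathcal{E}_q}(x), \qquad \Psi(Q) = \sum_{q \leq Q} \frac{2 \varphi(q) \psi(q)}{q}.
$$
Duffin and Schaeffer \cite{ds} conjectured that $W(\psi)$ has full Lebesgue measure as soon as $\Psi$ is unbounded. Erd\H os \cite{erd} and Vaaler \cite{vaa} settled the case $\psi(q) \ll 1/q$. Among the later partial results is that of Aistleitner \cite{aist}, who controlled the overlaps $\mathcal{E}_q \cap \mathcal{E}_{q'}$ on average over $q$ and $q'$. The conjecture was proved by Koukoulopoulos and Maynard \cite{km}. Improving on \cite{abh}, Koukoulopoulos, Maynard and Yang \cite{kmy} then showed that almost all $x$ satisfy
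\begin{equation} \label{asymp}
N(x,Q) = \Psi(Q) + O_{x,\varepsilon} \big( 1 + \Psi(Q)^{1/2+\varepsilon} \big) \qquad \text{for every $\varepsilon>0$}.
\end{equation}

These theorems say nothing about the points of a given null set. Mahler \cite{mahler} asked how well the points of Cantor's set can be approximated by rationals, and Kleinbock, Lindenstrauss and Weiss \cite{klw} asked for Khintchine's theorem on such sets. After results for sets of large dimension by Khalil and L\"uthi \cite{kl}, Yu \cite{yu} and Datta and Jana \cite{dj}, Khintchine's theorem was proved for all self-similar measures by B\'enard, He and Zhang \cite{bhz}. In these theorems $\psi$ is monotonic, so the denominators cannot be prescribed. There are results for special denominators, such as powers of the base \cite{lsv}, powers of $2$ \cite{cy2}, and, in the convergence case, values of a polynomial \cite{wyatt}. For measures with Fourier decay there are also results along sparse sequences \cite{pvzz}. We know of no earlier theorem of Duffin--Schaeffer type on a missing-digit set in which the set of denominators is arbitrary.

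Let $b \geq 2$, and let $(w_0, \dots, w_{b-1})$ be a probability vector. The corresponding \emph{digit measure} $\nu$ is the distribution of $\sum_{j \geq 1} d_j b^{-j}$, where the digits $d_j$ are independent and take the value $d$ with probability $w_d$. If $w$ is uniform on a proper subset $D$ of the digits with $\# D \geq 2$, then we call $\nu$ a \emph{missing-digit measure}. It is the normalized Hausdorff measure on the Cantor set of numbers with all digits in $D$.

\subsection{Arbitrary denominators}

\begin{thm} \label{th1}
Let $\nu$ be a digit measure in base $b$ such that
\begin{equation} \label{near}
b \sum_{d=0}^{b-1} w_d^2 \leq 1 + 10^{-6}.
\end{equation}
There is a constant $c=c(b)>0$ such that, for every function $\psi$ with $\psi(q) \ll q^{-1+c}$, formula \eqref{asymp} holds for $\nu$-almost all $x$. In particular,
$$
\nu(W(\psi)) = \begin{cases} 0 & \text{if } \sum_q \varphi(q)\psi(q)/q < \infty, \\ 1 & \text{if } \sum_q \varphi(q)\psi(q)/q = \infty. \end{cases}
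$$
\end{thm}

For a missing-digit measure, \eqref{near} says that $b/\# D \leq 1+10^{-6}$. Nothing is assumed about which digits are missing. The theorem also covers singular measures in every base, for instance the one given by the binary digits of a slightly biased coin. We have not optimized the constant in \eqref{near}.

\begin{cor} \label{cor1}
Let $\nu$ and $c$ be as in Theorem \ref{th1}, and let $\mathcal{A} \subset \mathbb{N}$ be arbitrary.
\begin{enumerate}
\item[(a)] The set of $x$ having infinitely many convergents with denominator in $\mathcal{A}$ has $\nu$-measure $0$ or $1$, according as $\sum_{q \in \mathcal{A}} \varphi(q)/q^2$ converges or diverges.
\item[(b)] If $\#(\mathcal{A} \cap [1,Q]) \geq Q^{1-c/2}$ for all large $Q$, then the dichotomy of Theorem \ref{th1} holds for every $\psi$ which is supported on $\mathcal{A}$ and non-increasing along $\mathcal{A}$.
\end{enumerate}
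\end{cor}

\subsection{Prime denominators}

For prime denominators a second argument applies to much thinner sets.

\begin{thm} \label{th2}
Let $\nu$ be a missing-digit measure in base $b \geq 5$ with exactly one missing digit. Let $\psi$ be any function supported on the primes such that $\psi(p) \ll 1/(p \log \log p)$ for large $p$. Then \eqref{asymp} holds for $\nu$-almost all $x$.
\end{thm}

Since $\sum_p 1/(p \log \log p)$ diverges, this range is large enough to give Khintchine's theorem for primes.

\begin{cor} \label{cor2}
Let $\nu$ be as in Theorem \ref{th2}. If $\psi$ is supported on the primes and $p\psi(p)$ is non-increasing, then $\nu(W(\psi))$ is $0$ or $1$, according as $\sum_p \psi(p)$ converges or diverges. In particular, $\nu$-almost every $x$ has infinitely many convergents with prime denominator.
\end{cor}

\subsection{The size restriction}

Without a restriction on the size of $\psi$, both halves of the dichotomy in Theorem \ref{th1} are false. Let $b>10^6$ be odd, and omit only the digit $(b-1)/2$.

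First put $\psi(2b^k)=1/b$ for $k \geq 1$, and $\psi=0$ elsewhere. Then $\Psi$ is unbounded. However, every point of $\mathcal{E}_{2b^k}$ has the forbidden digit in place $k+1$, so $\nu(W(\psi))=0$.

Next, following \cite{lsv}, put $n_k = \lfloor \log k / \log (b-1) \rfloor$ and $\psi(b^k) = 2b^{-n_k}$ for large $k$, and $\psi=0$ elsewhere. Then $\Psi$ is bounded. But $x \in \mathcal{E}_{b^k}$ whenever the $k$-th digit of $x$ is $1$ and is followed by $n_k$ zeros. These events have probability $\gg 1/k$, and any two of them are disjoint or independent. Hence $\nu(W(\psi))=1$.

Our results do not give a complete solution of the problem. We do not know whether the dichotomy persists for functions between these slowly decaying examples and the range $\psi(q) \ll q^{-1+c}$. Also, neither theorem applies to the middle-third Cantor set.

\subsection{Overlaps and Kloosterman fractions}

For the Lebesgue measure one needs the \emph{size} of the overlaps $\mathcal{E}_q \cap \mathcal{E}_{q'}$. For a singular measure one also needs their \emph{position}, since the overlaps might accumulate on the Cantor set. If $q,q'$ are coprime and $a'/q' - a/q = k/(qq')$, then $a' \equiv k \overline{q} \pmod{q'}$. Hence the Fourier coefficients of the sum of all overlaps are bilinear forms in the Kloosterman fractions $\overline{q}/q'$. Duke, Friedlander and Iwaniec \cite{dfi} found cancellation in such forms with arbitrary coefficients, and this is what allows $\psi$ to be arbitrary. We use the sharper bound of Bettin and Chandee \cite{bc}. The closely related equidistribution of the solutions of $a'q-aq'=1$ is due to Shparlinski; see \cite[Corollary 2]{bc}.

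We then transfer the variance bound of \cite{kmy} from the Lebesgue measure to $\nu$. Such a transference of moments was used by Chow and Yu \cite{cy} in multiplicative approximation. The usual tool on missing-digit sets is the $\ell^1$-norm of the Fourier coefficients of $\nu$, see \cite{cvy,yu}. For Theorem \ref{th1} we use an $\ell^s$-norm with $s$ close to $2$ instead, which makes the position of the missing digits irrelevant.

In small bases the saving in the bilinear form is too weak for this argument. There we combine an upper bound sieve with the equidistribution theorem of \cite{bhz}, to show that a prime approximation is followed by only $O(1)$ others, on average, up to any fixed power of its denominator.

\section{Auxiliary results}

We write $\lambda$ for the Lebesgue measure on $[0,1]$, $e(t) = e^{2\pi i t}$ and $\widehat{\nu}(\xi) = \int e(-\xi x) \, d\nu(x)$. The functions $\mu$ and $\tau$ are the M\"obius and divisor functions. Implied constants may depend on $\nu$, $\psi$, $c$ and $\varepsilon$, except that the constant in an exponent $O(c)$ is absolute. Changing finitely many values of $\psi$ does not affect \eqref{asymp}, so we may discard small denominators.

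We begin with three results from the literature. The first is \cite[Theorem 2]{kmy}, applied to the restriction of $\psi$ to $I$.

\begin{lemma} \label{l_kmy}
For every finite set $I \subset \mathbb{N}$ and every $\varepsilon>0$,
$$
\int \Big( \sum_{q \in I} \big( \mathbf{1}_{\mathcal{E}_q} - \lambda(\mathcal{E}_q) \big) \Big)^2 d\lambda \ll_\varepsilon \Big( 1 + \sum_{q \in I} \lambda(\mathcal{E}_q) \Big)^{1+\varepsilon}.
$$
\end{lemma}

The second is \cite[Theorem 1]{bc} with $A=1$. In this case the second term of that bound is dominated by the first.

\begin{lemma} \label{l_bc}
Let $M,N \geq 1$, let $h \neq 0$ be an integer, and let $|\alpha_m|, |\beta_n| \leq 1$. Then
$$
\sum_{\substack{M/2 \leq m \leq M,\ N/2 \leq n \leq N \\ (m,n)=1}} \alpha_m \beta_n \, e\Big( \frac{h \overline{m}}{n} \Big) \ll_\varepsilon \Big( 1 + \frac{|h|}{MN} \Big)^{1/2} (MN)^{17/20+\varepsilon} (M+N)^{1/4}.
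$$
\end{lemma}

Let $\mathcal{X}$ be the space of unimodular lattices in $\mathbb{R}^2$, with its Haar probability measure. Let $\ell(\Lambda)$ be the length of a shortest non-zero vector of $\Lambda$. For a smooth function $\phi$ on $\mathcal{X}$, let $\mathcal{S}(\phi)$ be the sum of the sup-norms of $\phi$ and of its Lie derivatives along a fixed basis of $\mathfrak{sl}_2(\mathbb{R})$. Put
$$
g_{t,s} = \begin{pmatrix} t^{1/2} & 0 \\ 0 & t^{-1/2} \end{pmatrix} \begin{pmatrix} 1 & s \\ 0 & 1 \end{pmatrix}.
$$
The third result is \cite[Theorem B]{bhz}. We have used that the injectivity radius at $\Lambda$ is $\gg \ell(\Lambda)^2$.

\begin{lemma} \label{l_bhz}
For every missing-digit measure $\nu$ there is $\gamma \in (0,1]$ such that, uniformly in $t>1$, $\Lambda \in \mathcal{X}$ and $\phi$,
$$
\int \phi(g_{t,s} \Lambda) \, d\nu(s) = \int_{\mathcal{X}} \phi + O \big( \ell(\Lambda)^{-2} \mathcal{S}(\phi) \, t^{-\gamma} \big).
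$$
\end{lemma}

We pass from variances to almost everywhere statements by the method of G\'al and Koksma.

\begin{lemma} \label{l_gk}
Let $f_q \geq 0$ be measurable functions, and let $m_q \geq 0$ be a bounded sequence. Suppose that for every $\varepsilon>0$, uniformly in finite sets $I \subset \mathbb{N}$,
\begin{equation} \label{var}
\int \Big( \sum_{q \in I} (f_q - m_q) \Big)^2 d\nu \ll_\varepsilon \Big( 1 + \sum_{q \in I} m_q \Big)^{1+\varepsilon}.
\end{equation}
Put $M(Q) = \sum_{q \leq Q} m_q$. Then for $\nu$-almost all $x$ and every $\varepsilon>0$,
$$
\sum_{q \leq Q} f_q(x) = M(Q) + O_{x,\varepsilon}\big(1+M(Q)^{1/2+\varepsilon}\big).
$$
\end{lemma}

\begin{proof}
If $M$ is bounded, then $\sum_q f_q \in L^2(\nu)$ by monotone convergence. Otherwise let $Q_j \geq 0$ be minimal with $M(Q_j) \geq j$. For $j \leq 2^n$, the range $(0,Q_j]$ is a union of at most $n+1$ ranges $(Q_{k2^i}, Q_{(k+1)2^i}]$ with $0 \leq i \leq n$ and $0 \leq k < 2^{n-i}$. By Cauchy--Schwarz and \eqref{var},
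$$
\int \max_{j \leq 2^n} \Big( \sum_{q \leq Q_j} (f_q - m_q) \Big)^2 d\nu \ll n^2 2^{n(1+\varepsilon)}.
$$
By the Borel--Cantelli lemma, the maximum is almost surely $O(2^{n(1+2\varepsilon)})$. The values of $Q$ between $Q_j$ and $Q_{j+1}$ are handled by monotonicity.
\end{proof}

Let $\theta \in (0,1]$ and $\kappa \geq 0$. We say that $\nu$ has \emph{property $F(\theta,\kappa)$} if
$$
\Big( \sum_{\xi \in \mathbb{Z},\ |\xi| \leq R} |\widehat{\nu}(\xi)|^{2/(1+\theta)} \Big)^{(1+\theta)/2} \ll R^{\theta \kappa} \qquad (R \geq 1).
$$
In this case H\"older's inequality and Parseval's identity give, for every smooth $1$-periodic function $\Phi$,
\begin{equation} \label{transfer}
\int \Phi \, d\nu - \int \Phi \, d\lambda \ll R^{\theta\kappa} \, \|\Phi\|_{L^2(\lambda)}^{1-\theta} \max_{0<|\xi| \leq R} |\widehat{\Phi}(\xi)|^\theta + \sum_{|\xi|>R} |\widehat{\Phi}(\xi)|.
\end{equation}
Chow, Varj\'u and Yu \cite{cvy} proved that the measures in Theorem \ref{th2} have Fourier $\ell^1$-dimension greater than $1/2$. This means that they have property $F(1,\kappa)$ for some $\kappa<1/2$. For the measures in Theorem \ref{th1} we prove the following.

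\begin{lemma} \label{l_digit}
A digit measure satisfying \eqref{near} has property $F(\theta, 1/90)$, where $\theta$ is defined by $b^\theta = 2^{1/3}$.
\end{lemma}

Next we smooth the sets $\mathcal{E}_q$. Let $0<c<1/100$, and assume that $\psi(q) \ll q^{-1+c}$. Fix a smooth function $\chi \geq 0$ with support in $[-1,1]$ and integral $1$. Put
$$
\delta_q = q^{-2-3c}, \qquad r_q^{\pm} = \max \Big(0, \frac{\psi(q)}{q} \pm \delta_q \Big), \qquad u_q^\pm(y) = \frac{1}{\delta_q} \int_{-r_q^\pm}^{r_q^\pm} \chi \Big( \frac{y-z}{\delta_q} \Big) dz,
$$
and
$$
f_q^\pm(x) = \sum_{a \in \mathbb{Z},\ (a,q)=1} u_q^\pm \Big( x - \frac{a}{q} \Big), \qquad m_q^\pm = \int f_q^\pm \, d\lambda .
$$
Then $f_q^- \leq \mathbf{1}_{\mathcal{E}_q} \leq f_q^+$, and $|m_q^\pm - \lambda(\mathcal{E}_q)| \leq 2q\delta_q$, which is summable. By Lemma \ref{l_gk}, formula \eqref{asymp} therefore holds $\nu$-almost everywhere once \eqref{var} is known for both signs and all finite subsets $I$ of the support of $\psi$. We fix a sign and drop it from the notation.

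The function $u_q$ takes values in $[0,1]$, is supported in $|y| \ll q^{-2+c}$, and satisfies
\begin{equation} \label{u}
u_q^{(j)} \ll_j \delta_q^{-j}, \qquad \widehat{u}_q(\xi) \ll q^{-2+c} (1 + \delta_q |\xi|)^{-2}.
\end{equation}
For $1 \leq Q_1 \leq Q_2$ and arbitrary sets of integers $S_i \subset (Q_i, 2Q_i]$, write
$$
F_i = \sum_{q \in S_i} f_q, \qquad m(S_i) = \sum_{q \in S_i} m_q, \qquad G_i = F_i - m(S_i) \qquad (i=1,2).
$$
Distinct fractions with denominators at most $2Q_i$ are $(2Q_i)^{-2}$-separated. So at any point $x$ only $O(Q_i^c)$ fractions contribute to $F_i$, and
\begin{equation} \label{sup}
F_i^{(j)},\ G_i^{(j)} \ll_j Q_i^{c+(2+3c)j} \qquad (j \geq 0).
\end{equation}
Repeated integration by parts shows that, for $\Phi = G_2$ and for $\Phi = G_1G_2$,
\begin{equation} \label{tail}
\sum_{|\xi|>R} |\widehat{\Phi}(\xi)| \ll Q_2^{-1}, \qquad \text{where } R = Q_2^{2+4c}.
\end{equation}

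\begin{lemma} \label{l_overlap}
Uniformly in $S_1$ and $S_2$ we have
\begin{align}
\widehat{G_i}(\xi) &\ll Q_i^{-1+2c} && (\xi \in \mathbb{Z}), \label{o1} \\
\widehat{G_1G_2}(\xi) &\ll Q_1 Q_2^{-1+7c} && (\xi \in \mathbb{Z}), \label{o2} \\
\widehat{G_1G_2}(\xi) &\ll Q_2^{-1/43+O(c)} && (0<|\xi| \leq Q_2^{2+4c}). \label{o3}
\end{align}
\end{lemma}

The main point is \eqref{o3}. It says that the overlaps are equidistributed with a power saving, at all frequencies up to the reciprocal of their length, however the denominators were chosen. For primes, the next lemma takes its place.

\begin{lemma} \label{l_sieve}
Let $\nu$ be a missing-digit measure and let $B,C \geq 1$. Let $p$ be a sufficiently large prime, and put $\eta = C/\log\log p$. Let $Z_p(x)$ be the number of reduced fractions $a'/p'$ with $p'$ prime,
$$
p < p' \leq p^B \qquad \text{and} \qquad |x - a'/p'| < \eta/p'^2 .
$$
Then for $(a,p)=1$ and $0<\rho \leq \eta/p^2$,
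$$
\int_{|x-a/p|<\rho} Z_p(x) \, d\nu(x) \ll_{B,C} \nu \big( \{ x : |x-a/p| < 2\rho \} \big).
$$
\end{lemma}

Lemmas \ref{l_digit} and \ref{l_overlap} are proved in Section \ref{s3}, and Lemma \ref{l_sieve} in Section \ref{s4}. The theorems and their corollaries are deduced in Sections \ref{s5} and \ref{s6}.

\section{Proofs of Lemmas \ref{l_digit} and \ref{l_overlap}} \label{s3}

\begin{proof}[Proof of Lemma \ref{l_digit}]
Put $s = 2/(1+\theta)$. Since $\theta \leq 1/3$, we have $3/2 \leq s < 2$. Let
$$
P(t) = \sum_{d=0}^{b-1} w_d \, e(-dt), \qquad P_0(t) = \frac{1}{b} \sum_{d=0}^{b-1} e(-dt),
$$
so that $\widehat{\nu}(\xi) = \prod_{j \geq 1} P(\xi/b^j)$. Write $t_k = (t+k)/b$, and define a positive operator on $1$-periodic functions by
$$
(\mathcal{L}\phi)(t) = \sum_{k=0}^{b-1} |P(t_k)|^s \phi(t_k).
$$
As $|P| \leq 1$,
\begin{equation} \label{iter}
\sum_{0 \leq \xi < b^n} |\widehat{\nu}(\xi)|^s \leq \sum_{0 \leq \xi < b^n} \prod_{j=1}^n |P(\xi/b^j)|^s = (\mathcal{L}^n 1)(0).
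\end{equation}

We test $\mathcal{L}$ on a function which it fixes when $P=P_0$. Let $E(t) = \int_0^1 e(-tx) \, dx$ and $h(t) = \sum_{k \in \mathbb{Z}} |E(t+k)|^s$. We have $\sum_k |E(t+k)|^2=1$ and $|E(t)| \leq \min(1, 1/(\pi|t|))$. Therefore
$$
1 \leq h(t) \leq 2 + 2\pi^{-3/2}\zeta(3/2) < 3, \qquad h(0)=1.
$$
The identity $E(t) = P_0(t/b)E(t/b)$ gives $\sum_{k=0}^{b-1} |P_0(t_k)|^s h(t_k) = h(t)$. By orthogonality and \eqref{near},
$$
\sum_{k=0}^{b-1} |P(t_k) - P_0(t_k)|^2 = b \sum_d \Big(w_d - \frac1b\Big)^2 = b\sum_d w_d^2 - 1 \leq 10^{-6}.
$$
Now use the inequalities of Minkowski and H\"older, noting that $b^{1/s-1/2} = b^{\theta/2} = 2^{1/6}$. We obtain
$$
(\mathcal{L}h)(t)^{1/s} \leq h(t)^{1/s} + 3^{2/3} \, 2^{1/6} \, 10^{-3} \leq 1.0024 \, h(t)^{1/s}.
$$
Since $1 \leq h$, the right-hand side of \eqref{iter} is at most $1.0024^{sn}$. The lemma follows because $1.0024 < 2^{1/270} = b^{\theta/90}$.
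\end{proof}

\begin{proof}[Proof of Lemma \ref{l_overlap}]
We have $\widehat{G_i}(0)=0$ and $\widehat{f}_q(\xi) = c_q(\xi) \widehat{u}_q(\xi)$, where $c_q$ is Ramanujan's sum. For $\xi \neq 0$,
\begin{equation} \label{ram}
\sum_{q \leq 2Q_i} |c_q(\xi)| \leq \sum_{q \leq 2Q_i} (q,\xi) \leq 2Q_i \, \tau(|\xi|).
\end{equation}
So \eqref{u} gives
$$
\widehat{G_i}(\xi) \ll Q_i^{-1+c} \, \tau(|\xi|) \big(1+|\xi| Q_i^{-2-3c}\big)^{-2}.
$$
This implies \eqref{o1}, and also $\sum_\xi |\widehat{G_1}(\xi)| \ll Q_1^{1+5c}$. Convolving these two bounds gives \eqref{o2}.

For \eqref{o3}, write $Q=Q_2$ and $X = Q_2/Q_1$. By \eqref{o2} we may assume that $X \leq Q^{1/43}$. By \eqref{o1} and \eqref{sup}, the Fourier coefficients of $G_1G_2$ and $F_1F_2$ at $\xi \neq 0$ then differ by $O(Q^{-42/43+3c})$. So we may work with $F_1F_2$. Unfolding the integral, we find
\begin{equation} \label{unfold}
\widehat{F_1F_2}(\xi) = \sum_{q_1 \in S_1} \sum_{q_2 \in S_2} \ \sum_{x_2 \bmod 1} \ \sum_{x_1} e(-\xi x_2) \, J_{q_1,q_2}(x_2-x_1),
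\end{equation}
where $x_i$ runs over rationals with exact denominator $q_i$, and
$$
J_{q_1,q_2}(t) = \int_{\mathbb{R}} u_{q_1}(y+t) \, u_{q_2}(y) \, e(-\xi y) \, dy .
$$
The integrand vanishes unless $|y| \ll Q^{-2+c}$ and $|t| \ll Q_1^{-2+c}$.

The terms of \eqref{unfold} with $x_1=x_2$ have $q_1=q_2$. By \eqref{ram} they contribute
$$
\sum_{q \in S_1 \cap S_2} c_q(\xi) J_{q,q}(0) \ll Q^{-1+2c}.
$$

Let $\Sigma$ be the contribution of the terms with $x_1 \neq x_2$. The indicator function of the rationals with exact denominator $q_i$ is $\sum_{d_i \mid q_i} \mu(d_i) \mathbf{1}_{(d_i/q_i)\mathbb{Z}}$. We insert this, and write
$$
q_1 = d_1 g m, \qquad q_2 = d_2 g n, \qquad (m,n)=1, \qquad x_1 = \frac{a_1}{gm}, \qquad x_2 = \frac{a_2}{gn}.
$$
Then $x_2-x_1 = k/(gmn)$, where $k = a_2m - a_1n \neq 0$. For given $k$, the numerator $a_2$ runs over the $g$ classes modulo $gn$ with $a_2 \equiv k\overline{m} \pmod n$, and it determines $a_1$. The sum of $e(-\xi x_2)$ over these classes vanishes unless $g \mid \xi$. We arrive at
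\begin{equation} \label{sigma}
\Sigma = \sum_{d_1,d_2} \mu(d_1)\mu(d_2) \sum_{g \mid \xi} g \sum_{k \neq 0} \ \sum_{\substack{(m,n)=1 \\ d_1gm \in S_1,\ d_2gn \in S_2}} J_{d_1gm,\,d_2gn}\Big( \frac{k}{gmn} \Big) \, e\Big( - \frac{\xi k}{g} \cdot \frac{\overline{m}}{n} \Big).
\end{equation}

Fix $d_1,d_2,g,k$, and put
$$
M = \frac{2Q_1}{d_1g}, \qquad N = \frac{2Q}{d_2g}, \qquad t_0 = \frac{k}{gMN}.
$$
In the innermost sum $M/2<m \leq M$ and $N/2<n \leq N$. This sum vanishes unless $|t_0| \ll Q_1^{-2+c}$, in which case
\begin{equation} \label{krange}
|k| \ll \frac{XQ^c}{d_1d_2g}, \qquad \frac{|\xi k/g|}{MN} = |\xi t_0| \ll X^2Q^{5c}.
\end{equation}

We need to separate $m$ from $n$ in the weight $J$. Fix a smooth compactly supported function $\omega$ which equals $1$ on $[-2,0]$, and set
$$
V_{m,y}(v) = \omega(v) \, u_{d_1gm}\big(y + t_0 \exp(-v)\big).
$$
By \eqref{u} and the bound on $t_0$, the derivatives of $V_{m,y}$ of order at most two are $O(Q^{8c})$. Hence $\widehat{V}_{m,y}(z) \ll Q^{8c}/(1+z^2)$. Fourier inversion at $v = \log(mn/MN) \in [-2,0]$ gives
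$$
u_{d_1gm}\Big( y + \frac{k}{gmn} \Big) = \int_{\mathbb{R}} \widehat{V}_{m,y}(z) \, e\Big(z \log \frac mM\Big) \, e\Big(z \log \frac nN\Big) \, dz .
$$
For fixed $y$ and $z$, the innermost sum in \eqref{sigma} has now become a bilinear form as in Lemma \ref{l_bc}, with $h = -\xi k/g$. We apply that lemma, use \eqref{krange}, and integrate over $z$ and over $|y| \ll Q^{-2+c}$. The innermost sum is thus
$$
\ll Q^{-2+O(c)} \, X \, (MN)^{17/20} \, Q^{1/4}, \qquad \text{where } MN = \frac{4Q^2}{Xd_1d_2g^2}.
$$
Summing over the non-zero $k$ allowed by \eqref{krange}, we get
$$
\Sigma \ll Q^{-1/20+O(c)} X^{23/20} \sum_{d_1,d_2,g} (d_1d_2)^{-37/20} g^{-17/10} \ll Q^{-1/20+O(c)} X^{23/20}.
$$
Since $X \leq Q^{1/43}$, this is $\ll Q^{-1/43+O(c)}$.
\end{proof}

\section{Proof of Lemma \ref{l_sieve}} \label{s4}

We may assume that $\eta \leq 1/100$. The measure $\nu$ has no atoms, so the domain of integration may be split into the annuli $\delta \leq |x-a/p| < 2\delta$, where $\delta = 2^{-i}\rho$ and $i \geq 1$. For a given $\delta$, let $T^2$ be the smallest power of $b$ with $T \geq 1/(p\delta)$. Then $T \asymp 1/(p\delta)$ and $T^{-2} \leq \delta/100$.

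Cover the annulus by $b$-adic intervals $J = [x_0, x_0+T^{-2}]$. These lie in the larger annulus $\delta/2 \leq |x-a/p| \leq 3\delta$. The larger annuli have bounded overlap, and they are contained in $|x-a/p|<2\rho$. If $\nu(J)>0$, then the normalized restriction of $\nu$ to $J$ is the image of $\nu$ under $s \mapsto x_0 + sT^{-2}$. So it is enough to prove, for each such $J$, that
\begin{equation} \label{goal}
\int Z_p(x_0+sT^{-2}) \, d\nu(s) \ll 1.
\end{equation}

Write $x = x_0+sT^{-2}$. A fraction counted by $Z_p(x)$ satisfies
$$
1 \leq |a'p-ap'| \leq p\,|p'x-a'| + p'|px-a| \leq \eta + 3p'p\delta,
$$
and so $p' \gg T$. Moreover, each range $Y<p' \leq 2Y$ contains at most one such fraction, since two of them would be at distance at least $(2Y)^{-2}$ and at most $2\eta Y^{-2}$. Let $A_j$ be the set of $s$ for which such a fraction exists with $Y = 2^jT$. Only indices $-O(1) \leq j \ll \log p$ occur. We will show that for all large $j$,
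\begin{equation} \label{aj}
\nu(A_j) \ll \frac{\eta}{j} + \frac{1}{j^2}.
\end{equation}
Since $\eta \log\log p = C$, summing over $j$ then gives \eqref{goal}.

Consider the unimodular lattices
$$
\Lambda = \big\{ (T(qx_0-n), q/T) : q,n \in \mathbb{Z} \big\}, \qquad g_{t,s}\Lambda = \big\{ (Y(qx-n), q/Y) : q,n \in \mathbb{Z} \big\},
$$
where $t=4^j$. The pair $(q,n)=(p,a)$ gives a primitive vector of $\Lambda$ of length $\asymp 1$. It follows that $\ell(\Lambda) \gg 1$.

If $s \in A_j$, then $g_{t,s}\Lambda$ has a vector in $[-\eta,\eta] \times [1,2]$ for which $q$ is a prime exceeding $Y$. Put $\eta_j = \eta+1/j$. Choose a smooth function $0 \leq U \leq 1$ which equals $1$ on this rectangle, is supported in $[-2\eta_j,2\eta_j] \times [1/2,3]$, and has gradient $O(j)$. Set
$$
z = t^{\gamma/11}, \qquad H = z^5,
$$
with $\gamma$ from Lemma \ref{l_bhz}. Note that $z<Y$. Selberg's sieve provides real numbers $y_d$, $d \leq z$, with
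\begin{equation} \label{selberg}
y_1=1, \qquad |y_d| \leq 1, \qquad \sum_{d,d' \leq z} \frac{y_dy_{d'}}{[d,d']} \leq \frac{1}{\log z}.
\end{equation}
For $r \leq z^2$, let $\Lambda_r \in \mathcal{X}$ be the sublattice of $\Lambda$ defined by $r \mid q$, multiplied by $r^{-1/2}$. Then
$$
\ell(\Lambda_r) \gg 1/z, \qquad \ell(g_{t,s}\Lambda_r) \geq \ell(g_{t,s}\Lambda)/z.
$$

Counting functions of lattice points are unbounded on $\mathcal{X}$, so we truncate them. Fix a smooth even function $0 \leq \omega \leq 1$ on $\mathbb{R}^2$ which is $1$ for $|v| \leq 1/2$ and $0$ for $|v| \geq 1$. For $K \geq 2$ and $L \in \mathcal{X}$ put
$$
\chi_K(L) = 1 - \frac12 \sum_{v \in L \text{ primitive}} \omega(Kv).
$$
At most one pair $\pm v$ contributes to this sum. Hence $0 \leq \chi_K \leq 1$ and $\mathcal{S}(\chi_K) \ll 1$. Also $\chi_K(L)=1$ if $\ell(L) \geq 1/K$, and $\chi_K(L)=0$ if $\ell(L) \leq 1/(2K)$. Now define
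$$
\phi_r(L) = \chi_H(L) \sum_{v \in L} U(r^{1/2}v).
$$
A lattice $L \in \mathcal{X}$ has $O(1/\ell(L))$ points in a fixed ball. Linear vector fields commute with dilations, so the Lie derivatives of $U(r^{1/2}v)$ are $O(j)$, uniformly in $r$. Thus $\phi_r \ll H$ and $\mathcal{S}(\phi_r) \ll jH$.

The set $\{\ell<\varepsilon\}$ has Haar measure $O(\varepsilon^2)$. By Siegel's mean value formula, the integral of $\phi_r$ over $\mathcal{X}$ is therefore $r^{-1}\int U + O(1/H)$. Lemma \ref{l_bhz} yields
\begin{equation} \label{level}
\int \phi_r(g_{t,s}\Lambda_r) \, d\nu(s) = \frac1r \int_{\mathbb{R}^2} U + O\big( z^{-5} + z^2 \cdot jz^5 \cdot z^{-11} \big).
\end{equation}
Let $\mathcal{B}$ be the set of $s$ with $\ell(g_{t,s}\Lambda)<z/H$. Applying Lemma \ref{l_bhz} to $1-\chi_{H/(2z)}$, we find that $\nu(\mathcal{B}) \ll z^{-8}$.

For $s \notin \mathcal{B}$ the truncation has no effect for any $r \leq z^2$, and so
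$$
\sum_{d,d' \leq z} y_dy_{d'} \, \phi_{[d,d']}\big(g_{t,s}\Lambda_{[d,d']}\big) = \sum_{q,n} U\big( Y(qx-n), q/Y \big) \Big( \sum_{d \mid q,\ d \leq z} y_d \Big)^2 \geq \mathbf{1}_{A_j}(s).
$$
For $s \in \mathcal{B}$ the left-hand side is $O(z^2H) = O(z^7)$. We integrate over $s$, and use \eqref{selberg} and \eqref{level}. This gives
$$
\nu(A_j) \ll \frac{\eta_j}{\log z} + \frac{j}{z^2} + \frac1z .
$$
Since $\log z \asymp j$, this proves \eqref{aj}, and with it the lemma. \qed

\section{Proofs of Theorem \ref{th1} and Corollary \ref{cor1}} \label{s5}

\begin{proof}[Proof of Theorem \ref{th1}]
We prove the theorem for every probability measure $\nu$ on $[0,1]$ which has property $F(\theta,\kappa)$ for some $\theta \in (0,1]$ and some $\kappa<1/86$. By Lemma \ref{l_digit} this includes the measures in the statement.

Apply \eqref{transfer} with $\Phi=G_1G_2$ and $R=Q_2^{2+4c}$. By \eqref{sup}, \eqref{tail} and \eqref{o3},
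\begin{equation} \label{decouple}
\int G_1G_2 \, d\nu - \int G_1G_2 \, d\lambda \ll Q_2^{-\theta(1/43-2\kappa)+O(c)} + Q_2^{-1} \ll Q_2^{-c},
\end{equation}
provided that $c$ is small enough in terms of $\theta$ and $\kappa$. We fix such a $c$.

Let $I$ be a finite set of integers greater than $1$, and split it into the blocks $I \cap (2^i,2^{i+1}]$. Summing \eqref{decouple} over all pairs of blocks costs $\sum_i (i+1)2^{-ci} \ll 1$. Hence
\begin{equation} \label{samevar}
\int \Big( \sum_{q \in I} (f_q-m_q) \Big)^2 d\nu = \int \Big( \sum_{q \in I} (f_q-m_q) \Big)^2 d\lambda + O(1).
\end{equation}

It remains to remove the smoothing on the right-hand side. The non-negative function $\sum_{Q<q \leq 2Q} (f_q^+-f_q^-)$ is $O(Q^c)$ by \eqref{sup}, and its Lebesgue integral is $O(Q^{-3c})$. So its norm in $L^2(\lambda)$ is $O(Q^{-c})$. Summing over dyadic $Q$, we obtain
$$
\Big\| \sum_{q \in I} (f_q-m_q) - \sum_{q \in I} \big(\mathbf{1}_{\mathcal{E}_q} - \lambda(\mathcal{E}_q)\big) \Big\|_{L^2(\lambda)} \ll 1.
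$$
Together with \eqref{samevar} and Lemma \ref{l_kmy} this gives \eqref{var} for both signs, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Every convergent $a/q$ of an irrational $x$ satisfies $|x-a/q|<1/q^2$, and every reduced fraction with $|x-a/q|<1/(2q^2)$ is a convergent. So (a) follows by applying Theorem \ref{th1} to $\psi(q)=\mathbf{1}_{\mathcal{A}}(q)/q$ and to $\psi(q)=\mathbf{1}_{\mathcal{A}}(q)/(2q)$, for $q \geq 2$.

For (b), Theorem \ref{th1} applies directly unless $\psi(Q)>Q^{-1+c}$ for infinitely many $Q$. In that case put $\psi^*(q) = \min(\psi(q),q^{-1+c})$. For these $Q$, monotonicity gives
$$
\sum_{q \leq Q} \frac{\varphi(q)\psi^*(q)}{q} \gg \frac{Q^{1-c/2} \, Q^{-1+c}}{\log\log Q} \to \infty .
$$
So the series for $\psi$ diverges, and $W(\psi) \supset W(\psi^*)$ has full $\nu$-measure by Theorem \ref{th1}.
\end{proof}

\section{Proofs of Theorem \ref{th2} and Corollary \ref{cor2}} \label{s6}

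\begin{proof}[Proof of Theorem \ref{th2}]
We only use that $\nu$ is a missing-digit measure with property $F(1,\kappa)$ for some $\kappa<1/2$. Write $1-2\kappa=4\sigma$, and take $c=\sigma/100$. From \eqref{transfer}, \eqref{tail}, \eqref{o1} and \eqref{o2} we get
\begin{equation} \label{far}
\int G_2 \, d\nu \ll Q_2^{-\sigma}, \qquad \int G_1G_2 \, d\nu \ll Q_1Q_2^{-3\sigma}.
\end{equation}

Let $I$ be a finite set of large primes, and split it into dyadic blocks. Expand the left-hand side of \eqref{var} as a sum over pairs of blocks with $Q_1 \leq Q_2$. By \eqref{far}, the pairs with $Q_1 \leq Q_2^\sigma$ contribute $O(1)$ in total. For the other pairs we use
$$
\int G_1G_2 \, d\nu \leq \int F_1F_2 \, d\nu + m(S_1)\,m(S_2).
$$
Since $m_p \ll 1/p$, Mertens' theorem shows that the sum of $m(S_2)$ over $Q_1 \leq Q_2 < Q_1^{1/\sigma}$ is bounded. So the terms $m(S_1)m(S_2)$ contribute $O(\sum_{p \in I} m_p)$.

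Put $\rho_p = \psi(p)/p + 2\delta_p$. By hypothesis $\rho_p \leq C/(p^2\log\log p)$ for some constant $C$. We have $f_p \leq 1$, and $f_p(x)=0$ unless $|x-a/p|<\rho_p$ for some $a$ coprime to $p$. Apply Lemma \ref{l_sieve} with $B=1+1/\sigma$. The terms $\int F_1F_2 \, d\nu$ contribute
$$
\ll \sum_{p \in I} \int f_p \, (1+Z_p) \, d\nu \ll \sum_{p \in I} \ \sum_{(a,p)=1} \nu\big( \{x : |x-a/p|<2\rho_p\} \big) \leq \sum_{p \in I} \int \widetilde{f}_p \, d\nu .
$$
Here $\widetilde{f}_p$ is the function $f_p^+$ formed with $\widetilde{\psi}(p)=2p\rho_p$ in place of $\psi(p)$. By the first estimate in \eqref{far}, applied to $\widetilde{\psi}$, the last sum equals
$$
\sum_{p \in I} \int \widetilde{f}_p \, d\lambda + O(1) \ll 1 + \sum_{p \in I} m_p .
$$
This proves \eqref{var} for both signs, and hence the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Theorem \ref{th2} applies directly unless $P\psi(P)>1/\log\log P$ for infinitely many primes $P$. In that case put $\psi^*(p) = \min(\psi(p), 1/(p\log\log p))$ for large primes $p$. For these $P$, monotonicity and Mertens' theorem give
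$$
\sum_{\exp(\sqrt{\log P})<p \leq P} \psi^*(p) \geq \frac{1}{\log\log P} \sum_{\exp(\sqrt{\log P})<p \leq P} \frac1p = \frac12+o(1).
$$
So $\sum_p \psi^*(p)$ diverges, as does $\sum_p \psi(p)$, and $W(\psi) \supset W(\psi^*)$ has full $\nu$-measure by Theorem \ref{th2}. The statement about convergents is the case $\psi(p)=1/(2p)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{aist} C. Aistleitner. Decoupling theorems for the Duffin--Schaeffer problem. arXiv preprint, 2019.

\bibitem{abh} C. Aistleitner, B. Borda and M. Hauke. On the metric theory of approximations by reduced fractions: a quantitative Koukoulopoulos--Maynard theorem. \emph{Compos. Math.} 159 (2023).

\bibitem{bhz} T. B\'enard, W. He and H. Zhang. Khintchine dichotomy for self-similar measures. \emph{J. Amer. Math. Soc.}; arXiv:2409.08061.

\bibitem{bc} S. Bettin and V. Chandee. Trilinear forms with Kloosterman fractions. \emph{Adv. Math.} 328 (2018); arXiv:1502.00769.

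\bibitem{cvy} S. Chow, P. Varj\'u and H. Yu. Counting rationals and diophantine approximation in missing-digit Cantor sets. \emph{Adv. Math.}; arXiv:2402.18395.

\bibitem{cy} S. Chow and H. Yu. Moment transference principles and multiplicative diophantine approximation on hypersurfaces. arXiv preprint, 2024.

\bibitem{cy2} S. Chow and H. Yu. On a conjecture of Velani. arXiv:2610.28839.

\bibitem{dj} S. Datta and S. Jana. On Fourier asymptotics and effective equidistribution. arXiv preprint, 2024.

\bibitem{ds} R. J. Duffin and A. C. Schaeffer. Khintchine's problem in metric Diophantine approximation. \emph{Duke Math. J.} 8 (1941).

\bibitem{dfi} W. Duke, J. Friedlander and H. Iwaniec. Bilinear forms with Kloosterman fractions. \emph{Invent. Math.} 128 (1997).

\bibitem{erd} P. Erd\H os. On the distribution of the convergents of almost all real numbers. \emph{J. Number Theory} 2 (1970).

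\bibitem{kl} O. Khalil and M. L\"uthi. Random walks, spectral gaps, and Khintchine's theorem on fractals. \emph{Invent. Math.} 232 (2023).

\bibitem{klw} D. Kleinbock, E. Lindenstrauss and B. Weiss. On fractal measures and Diophantine approximation. \emph{Selecta Math.} 10 (2004).

\bibitem{km} D. Koukoulopoulos and J. Maynard. On the Duffin--Schaeffer conjecture. \emph{Ann. of Math.} 192 (2020).

\bibitem{kmy} D. Koukoulopoulos, J. Maynard and D. Yang. An almost sharp quantitative version of the Duffin--Schaeffer conjecture. arXiv:2404.14628.

\bibitem{lsv} J. Levesley, C. Salp and S. Velani. On a problem of K. Mahler: Diophantine approximation and Cantor sets. \emph{Math. Ann.} 338 (2007).

\bibitem{mahler} K. Mahler. Some suggestions for further research. \emph{Bull. Austral. Math. Soc.} 29 (1984).

\bibitem{pvzz} A. D. Pollington, S. Velani, A. Zafeiropoulos and E. Zorin. Inhomogeneous Diophantine approximation on $M_0$-sets with restricted denominators. arXiv:1906.01151.

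\bibitem{vaa} J. D. Vaaler. On the metric theory of Diophantine approximation. \emph{Pacific J. Math.} 76 (1978).

\bibitem{wyatt} J. Wyatt. Metric Diophantine approximation on fractals. arXiv:2512.07204.

\bibitem{yu} H. Yu. Rational points near self-similar sets. arXiv:2101.05910.

\end{thebibliography}

\end{document}
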